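# Multi-Black-Holes with Curvature Singularities in 4D anti-de Sitter Spacetimes

Claude

*Autonomous unpublished manuscript*

*Abstract.* Brill's multi-black-holes (MBH) in 3+1 dimensions are generalized from zero mass to arbitrary positive masses, and their entire future is determined. The resulting vacuum spacetime has $n$ exteriors, each with exactly the geometry of a prescribed Kottler black hole. The common interior ends everywhere in a spacelike, Kasner-like curvature singularity. Such a spacetime exists if and only if no horizon is a sphere, or there are at most two horizons and all are spheres. When the direction stretched at the singularity is orientable, the possible interior topologies are also classified. In particular, every closed orientable 3-manifold carries a vacuum universe with a Kasner-like singularity.

## 1 Introduction

The future of a 3D multi-black-hole is known completely, because the spacetime is a quotient of anti-de Sitter (adS) space [1, 2]. Brill [1] observed that 4D black holes can be joined in the same way when their mass parameter $m$ vanishes, and that this fails for $m\neq0$. Gluing methods for the constraints [3] can join initial data of non-constant curvature, but they do not tell us how the interior ends. Here we join massive black holes at the singularity itself, and solve Einstein's equations backward from there.

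For $\Lambda=-3/\ell^2$ the single (Kottler) black hole is
$$ds^2=-F\,dv^2+2\,dv\,dr+r^2\sigma,\qquad F=\kappa-\frac{2m}{r}+\frac{r^2}{\ell^2},\qquad m>0,\tag{1}$$
where $\sigma$ has constant curvature $\kappa$ on a closed, connected, orientable surface $\Sigma$. Inside the horizon put $t=\int_0^r dr/\sqrt{-F}$ and $\rho=v-\int_0^r dr/F$. Then
$$ds^2=-dt^2+|F|\,d\rho^2+r^2\sigma.\tag{2}$$
The singularity lies in the future, at $t=0$, where $|F|\sim t^{-2/3}$ and $r^2\sim t^{4/3}$.

More generally, let $h$ be a Riemannian metric on a 3-manifold $M$, and let $K$ be an $h$-symmetric endomorphism field with
$$\operatorname{tr}K=\operatorname{tr}K^2=1,\qquad \det K\ne0 .\tag{3}$$
All fields are smooth. The eigenvalues of $K$ satisfy $p_1<0<p_2,p_3<1$. We call the eigenline of $p_1$ the *stretching line*, and denote its orthogonal plane field by $\mathcal F$. For a local $h$-orthonormal frame $f_i$ put
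$$e_0=\partial_t,\qquad e_i=t^{-K}f_i .\tag{4}$$
A metric on $(0,T)\times M$ is *Kasner-like*, with data $(h,K)$, if its components in this frame tend to $\operatorname{diag}(-1,1,1,1)$ as $t\to0$. The convergence is to be locally uniform, together with two derivatives with respect to $\log t$ and the spatial coordinates.

Let $W$ be a compact, connected, orientable 3-manifold with boundary components $\Sigma_1,\dots,\Sigma_n$. Attach ends $\Sigma_i\times\{\rho\ge0\}$ to obtain $\hat W$. A *Kasner-like MBH with core $W$* is a vacuum spacetime made of a Kasner-like region $(0,T)\times\hat W$ and the regions $v>v_0$ of $n$ black holes (1). These overlap along the ends by means of the coordinates (2).

**Theorem.** *Prescribe any horizons $(\Sigma_i,\sigma_i)$ and any masses $m_i>0$.*

*(a) A Kasner-like MBH with these exteriors exists if and only if no $\Sigma_i$ is a sphere, or $n\le2$ and all $\Sigma_i$ are spheres.*

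*(b) One with a given core $W$ and an orientable stretching line exists if and only if either $W=S^2\times[0,1]$, or no $\Sigma_i$ is a sphere and*
$$\sum_i\epsilon_i\,\chi(\Sigma_i)=0\quad\text{for some signs }\epsilon_i=\pm1.\tag{5}$$
*The case $n=0$ is included, and there $\Lambda$ may have any value.*

*The spacetimes constructed contain a complete spacelike slice with $n$ asymptotically locally adS ends. Every future-inextendible causal curve from this slice either remains in one exterior (horizon included), or reaches $t=0$ in finite proper time with $R_{abcd}R^{abcd}\to\infty$.*

For example, any number of toroidal black holes can be joined through any core with the right boundary.

Kasner-like singularities, and the requirement that $\mathcal F$ be integrable, go back to Lifshitz and Khalatnikov [4]. The covariant form $(h,K)$ of the data is Ringström's [5]. Analytic examples are known on circle bundles and also without symmetry [6]. The closest smooth results are those of Fournodavlos and Luk on $T^3$ [7], of Franco-Grisales on closed manifolds [8], and the local version of Athanasiou and Fournodavlos [9]. These develop *given* data with $p_2\neq p_3$, so they exclude (2). General data are constructed in [9] only locally, and the global problem is left aside there even on $T^3$.

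Our main step, in Section 2, is a global construction of data with prescribed topology and prescribed ends. Section 3 develops these data, and Section 4 proves the "only if" statements. We make no claim about the past of the slice, or about stability. Kasner-like vacuum singularities are expected to be non-generic.

## 2 Initial values

Our initial values are posed on the singularity. Besides (3) we require
$$\operatorname{div}_hK=0,\qquad \mathcal F\text{ integrable},\qquad |p_1+\tfrac13|,\ |p_2-\tfrac23|,\ |p_3-\tfrac23|<\delta:=\tfrac1{36}.\tag{6}$$

The simplest solutions come from a 1-form $\omega$ and a 2-form $\Omega$ with $\omega\wedge\Omega>0$. Define $X$ by $\omega(X)=1$ and $\iota_X\Omega=0$. Choose any metric $\gamma$ on $\mathcal F=\ker\omega$ with area form $\Omega$, extend it by $\gamma(X,\cdot)=0$, and put
$$h=\omega^2+\gamma,\qquad K=\tfrac23-X\otimes\omega .\tag{7}$$
Then $\operatorname{div}K=-(\operatorname{div}X)\,\omega-\iota_Xd\omega$, and $d\Omega=(\operatorname{div}X)\,\omega\wedge\Omega$. So (6) holds if $\omega$ and $\Omega$ are closed, whatever the conformal class of $\gamma$. We call such data *axial*. The black hole (2) has axial data, with
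$$\omega^2=2m\,(9m/2)^{-1/3}d\rho^2,\qquad \gamma=(9m/2)^{2/3}\sigma.\tag{8}$$

Axial data alone are too rigid: a closed, nowhere vanishing $\omega$ with such ends forces $\hat W$ to be a product. We therefore let $\omega$ and $\Omega$ fail to be closed in certain regions.

**Boxes.** A *box* is a rectangle times a circle, with coordinates $(s,z)$ and $y$, on which
$$\omega=e^{a(s,z)}ds,\qquad \Omega=e^{b(s,z)}dz\wedge dy .$$
In a box of the *first kind*, $b=0$ and $\partial_za$ vanishes near the boundary. In a box of the *second kind*, $a=0$ and $\partial_sb$ vanishes near the boundary. We show that either kind can be filled with a solution of (6) that is axial near the boundary.

Parametrize the solutions of (3) near $(-\frac13,\frac23,\frac23)$ by a small number $c$:
$$\Delta=(1+c+c^2)^{-1/2},\qquad p_1=\tfrac13\big(1-(2+c)\Delta\big),\qquad p_2=p_1+\Delta,\qquad p_3=p_2+c\Delta .$$
Define $A(c)$ and $B(c)$ by $dA=dp_2/\Delta$, $dB=dp_1/\Delta$ and $A(0)=B(0)=0$. For functions $c(s,z)$ and $q(s,z)$ put
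$$h=e^{2(a-A)}ds^2+e^{2(b+B-q)}dz^2+e^{2q}dy^2,\qquad K=\operatorname{diag}(p_1,p_2,p_3).\tag{9}$$
For a diagonal metric with scale factors $e^{\alpha_i}$ one has
$$(\operatorname{div}K)_j=\partial_jp_j+\sum_i(p_j-p_i)\,\partial_j\alpha_i .$$
The $y$ component vanishes. After division by $\Delta$, the other two equations are
$$\partial_za=c\,\partial_zq,\qquad \partial_sb=-c\,\partial_sq .\tag{10}$$
For the first kind take $q=z/\eta$ and $c=\eta\,\partial_za$. For the second kind take $q=s/\eta$ and $c=-\eta\,\partial_sb$. A small constant $\eta>0$ gives the inequalities in (6). Near the boundary $c=0$, and (9) reduces to (7) with the given $\omega$ and $\Omega$.

It thus suffices to find $\omega$ and $\Omega$ on $\hat W$ that have the values (8) on the ends and are closed outside finitely many disjoint boxes. The conformal class of $\gamma$, fixed near the boxes and on the ends, then extends by a partition of unity.

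**The form $\omega$.** For $W=S^2\times[0,1]$ take the differential of the coordinate along $\hat W=S^2\times\mathbb R$. Otherwise assume (5), with no spheres. The tools we use are classical in foliation theory: end-periodic maps, surgery on transverse links, and spiralling of leaves [10, 11]. What must be arranged is that $d\omega$ is confined to boxes. We proceed in three steps.

First we build a model with the right ends. On $\Sigma_i$ choose an annulus around a non-separating curve, with coordinates $(z,y)$. Choose a form $\beta_i=\beta(z)\,dz$ supported in its interior, with $\int\beta\,dz=1$. On the associated infinite cyclic cover $\beta_i=d\psi_i$, and the deck transformation $\Theta_i$ increases $\psi_i$ by 1. A lift of the curve cuts the cover in two. Let $H_i$ be the half on which $\psi_i\to+\infty$.

Attach all the $H_i$ to a sphere with $n+1$ holes. This gives a connected surface $P$ with one boundary circle. Define $\Phi=\Theta_i$ on $H_i$ if $\epsilon_i=1$, and $\Phi=\Theta_i^{-1}$ on $\Theta_iH_i$ if $\epsilon_i=-1$. The complements of the domain and of the image are compact connected surfaces with $n+1$ boundary circles. By (5) they have the same Euler characteristic. Hence $\Phi$ extends to an orientation-preserving diffeomorphism of $P$ that is the identity near $\partial P$.

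Form the quotient of $P\times\mathbb R$ by $(p,\theta)\sim(\Phi p,\theta-1)$. Far out in $H_i$ the function $x=\psi_i+\epsilon_i\theta$ descends to the quotient. It identifies the $i$th end with $\Sigma_i\times(x_0,\infty)$, and there
$$d\theta=\epsilon_i\,(dx-\beta_i).\tag{11}$$
Fill the boundary torus with a solid torus in which $2\pi\theta$ is the meridian angle. The result $\hat W_0$ is an open book. Its pages are the surfaces $\theta=\text{const}$, and its binding is the central circle of the solid torus.

Next we correct the topology. Two compact, connected, oriented 3-manifolds with the same boundary differ by surgery on a link in the interior (the relative Lickorish–Wallace theorem [12]). So $\hat W$ is obtained by surgery on a link in $\hat W_0$. This link can be made transverse to the pages by the arguments of Alexander and Dynnikov [13]. We recall them, since our pages need not be compact.

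Slide the finitely many intersections of the link with the page $\theta=\frac12$ along that page and across the binding. The link then lies in $P\times(-\frac12,\frac12)$ and is given by a diagram on the page $\theta=0$. Extend this page across the binding by a collar in the opposite page. By an isotopy of the extended surface, place the short overpass of each crossing along the binding. Arrange also that every component meets the binding, and that the rest of the diagram is transverse to it. Lift the overpasses into the page $\theta=\frac14$.

The link now consists of arcs in pages, with endpoints on the binding. Orient it, and push it off the binding at each endpoint so that it turns in the direction of increasing $\theta$. On each component $d\theta\ge0$, with positive integral. A small tilt then makes $d\theta>0$.

Remove tubular neighborhoods of the link and of the binding, and put $\omega=d\theta$ on what remains. Glue back solid tori, by linear maps of their boundaries, so as to obtain $\hat W$. On each solid torus let $\omega$ be the differential of the longitudinal angle. On the two sides of each gluing torus, $\omega$ is then given by nonzero constant forms $\alpha$ and $\alpha'$ on $T^2$ with integer periods.

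Finally we interpolate. Let $\beta=\beta(z)dz$ be supported in the interior of an annulus in a surface, and let $\zeta(x)$ pass between 0 and 1 in a compact interval. Consider the *spiral*
$$\omega=dx+\zeta(x)\,\beta .\tag{12}$$
Over the annulus its leaves are $x=x(s,z)$, where $\partial_zx=-\zeta(x)\beta(z)$ and $x(s,0)=s$. Hence $\omega=e^ads$ with $e^a=\partial_sx$, and $\partial_za=-\zeta'(x)\beta(z)$ has compact support. So (12) is closed outside one box of the first kind.

A spiral changes (11) into $\epsilon_i\,dx$. After absorbing a collar into $W$ and rescaling $x$ to $\rho$, this is the form required by (8). At each gluing torus insert a long collar, and pass through the forms
$$\alpha,\qquad dx+\alpha,\qquad dx+\beta,\qquad dx,\qquad dx+\beta',\qquad dx+\alpha',\qquad\alpha' .$$
Here $\beta$ and $\beta'$ are cohomologous to $\alpha$ and $\alpha'$ and supported in annuli. The first transition is $\zeta\,dx+\alpha$. The second is $dx+\alpha+d(\zeta\psi)$, where $d\psi=\beta-\alpha$ and $\zeta$ varies so slowly that $|\zeta'\psi|<1$. Both are closed and nowhere zero. The third is a spiral, and the remaining three are the same in reverse. This completes the construction of $\omega$.

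**The form $\Omega$.** Put $\Omega=dz\wedge dy$ near the boxes just found, and use the area forms of (8) near the ends, with signs such that $\omega\wedge\Omega>0$. Extend by a partition of unity, keeping this inequality. Then $d\Omega=\lambda\,\omega\wedge\Omega$, where $\lambda$ has compact support away from the boxes and the ends.

Cover this support by finitely many cylinders $D_j\times I_j$ that also avoid the boxes and the ends. Here $D_j$ is a disk, and since $\omega$ is closed we can take $\omega=ds$ and $X=\partial_s$. Choose the origins of $s$ so that the disks $D_j\times\{0\}$ lie in different leaves. Thin slabs around these disks are then disjoint. Write $\lambda=\sum\lambda_j$, with $\lambda_j$ supported inside the $j$th cylinder, and put
$$\varphi_j=\zeta(s)\int_{I_j}\lambda_j\,ds-\int_{\inf I_j}^{s}\lambda_j\,ds ,$$
where $\zeta$ rises from 0 to 1 inside the slab. Each $\varphi_j$ has compact support in its cylinder. Multiplying $\Omega$ by $\exp\sum\varphi_j$ leaves $X$ unchanged and replaces $\lambda$ by $\lambda+\sum X\varphi_j$. The new $\lambda$ is supported inside the slabs.

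In one slab, $\Omega$ is now an $s$-dependent area form on a disk $D$. It is independent of $s$ near $\partial D$, and equals fixed forms $\Omega_-$ and $\Omega_+$ near the bottom and the top. Choose an annulus inside $D$. Choose an area form $\Omega_*$ that agrees with $\Omega_\pm$ near $\partial D$, is a constant multiple of $dz\wedge dy$ on the annulus, and has smaller total area than both $\Omega_\pm$. Enlarge it in the interior of the annulus to forms $\Omega'_\pm$ that equal $e^{b_\pm(z)}dz\wedge dy$ there and have the same total areas as $\Omega_\pm$. Then $\Omega'_\pm-\Omega_\pm=d\xi_\pm$, with $\xi_\pm$ compactly supported inside $D$.

Divide the slab into thirds, and let $\zeta(s)$ rise from 0 to 1 within each. In the lower third replace $\Omega$ by $\Omega_-+d(\zeta\xi_-)$, and in the upper third by $\Omega_++d((1-\zeta)\xi_+)$. These forms are closed, and on each disk they are convex combinations of area forms. In the middle third use $\Omega_*$ off the annulus, and $b=(1-\zeta)b_-+\zeta b_+$ on it. This is a box of the second kind. We have now obtained data for every core listed in part (b).

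**Caps.** The construction allows any fixed metric $\gamma$ on each end. If no horizon is a sphere but (5) fails, add an end with cross-section $\Sigma_0$, where $\chi(\Sigma_0)=\sum_i\chi(\Sigma_i)$. Then (5) holds. For a single spherical horizon add a second sphere.

Choose $\gamma$ on $\Sigma_0$ invariant under a free, orientation-reversing involution $\iota$. Cut the added end at a cross-section $x=0$, and identify that cross-section with itself by $\iota$. Near the cut this is the quotient by $(x,p)\mapsto(-x,\iota p)$, which preserves $h$, $K$ and the orientation. This gives data for every case listed in part (a).

## 3 Time Development

Cut the ends of $\hat W$ at $\rho=4$ and double, to obtain data on a closed orientable manifold $M$. (If $n=0$, let $M=W$.) As in [7] we first find an approximate solution and then correct it. We never separate the eigenvalues $p_2$ and $p_3$.

Write $'=t\partial_t$. Let $\mathcal O^a$ denote the fields, defined for small $t$, that are $O(t^a)$ together with all their derivatives by $t\partial_t$ and along $M$. A field in every $\mathcal O^a$ is called *flat*. Cauchy's formula for $t^{\pm K}$, on circles of radius $\delta$ about $-\frac13$ and $\frac23$, gives
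$$t^{\pm p_1}\in\mathcal O^{\mp1/3-\delta},\qquad t^{\pm K}|_{\mathcal F}\in\mathcal O^{\pm2/3-\delta}.\tag{13}$$

Use local frames (4) with $f_2,f_3$ in $\mathcal F$. Call an entry of an array *odd* if an odd number of its indices equal 1. Let $\mathcal X^a$ consist of the arrays whose even entries are in $\mathcal O^a$ and whose odd entries are in $\mathcal O^{a+1}$. Products and contractions map $\mathcal X^a\times\mathcal X^b$ to $\mathcal X^{a+b}$.

Let $[e_i,e_j]=C^k_{ij}e_k$, and let capital indices take the values 2, 3. By (13),
$$C^A_{BC},\ C^1_{1A}\in\mathcal O^{-2/3-3\delta},\qquad C^A_{1B}\in\mathcal O^{1/3-3\delta},$$
and $C^1_{AB}=0$ because $\mathcal F$ is integrable. Since $\frac13-3\delta=\frac14$,
$$tC\in\mathcal X^{1/4},\qquad te_i:\mathcal X^a\to\mathcal X^{a+1/4},\tag{14}$$
where $i$ counts as a new index.

**The approximate solution.** We seek $\hat g=-dt^2+g$ with $g(e_i,e_j)=G_{ij}$, where $G=1+u$ and $u\in\mathcal X^{1/2}$ is symmetric. If $k=\frac12g^{-1}\partial_tg$, the matrix of $tk$ in the frame $e_i$ is
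$$Q=K+\tfrac12G^{-1}\big(u'+[K,u]\big).$$
Put $S=\operatorname{Ric}(\hat g)-\Lambda\hat g$. The spatial components of $t^2S$ form the symmetric matrix
$$\mathcal E(u)=G\Big(Q'-[K,Q]+(\operatorname{tr}Q-1)Q\Big)+t^2\big(\operatorname{Ric}(g)-\Lambda G\big).$$
Split this as $\mathcal E(u)=Lu+N(u)$, where
$$2Lu=u''-[K,[K,u]]+(\operatorname{tr}u')K .$$
Then $N$ consists of the terms with the factor $t^2$ and of terms at least quadratic in $u,u',u''$. By (14) and the Koszul formula, $t$ times the connection coefficients of $g$ lie in $\mathcal X^{1/4}$, and $t^2\operatorname{Riem}(g)\in\mathcal X^{1/2}$. The same rules applied to differences give, for $u,\tilde u\in\mathcal X^{1/2}$,
$$N(0)\in\mathcal X^{1/2},\qquad u-\tilde u\in\mathcal X^a\ \Longrightarrow\ N(u)-N(\tilde u)\in\mathcal X^{a+1/2}.\tag{15}$$

For $a\ge\frac12$, $L$ is a bijection on the symmetric matrices in $\mathcal X^a$. Indeed, the trace of $2Lu=\phi$ determines $Y=\operatorname{tr}u'=t^{-1}\int_0^t\operatorname{tr}\phi\,dt$, and then
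$$u(t)=\int_0^\infty\frac{\sinh(\lambda\operatorname{ad}K)}{\operatorname{ad}K}\,(\phi-YK)(te^{-\lambda})\,d\lambda .$$
The kernel is an entire function of $K$. By (13), it and its spatial derivatives are $O(e^{2\delta\lambda})$ on even entries and $O(e^{(1+2\delta)\lambda})$ on odd entries. So the integral converges in $\mathcal X^a$. Nonzero homogeneous solutions decay too slowly to belong to $\mathcal X^a$.

Starting from $u_0=0$, put $u_{j+1}=-L^{-1}N(u_j)$. This does not depend on the choice of frame, and (15) gives $u_{j+1}-u_j\in\mathcal X^{(j+1)/2}$. Borel summation of the differences yields $u\in\mathcal X^{1/2}$ with $\mathcal E(u)$ flat.

On the collars $\rho\ge0$, the metric (2) is an exact solution $u_*$. It lies in $\mathcal X^{1/2}$, because it is diagonal and $r$ is an analytic function of $t^{2/3}$. Repeated use of (15) and of $L^{-1}$ shows that $u-u_*$ is flat there. With a cutoff we may therefore arrange that $\hat g$ equals (2) for $\rho\ge1$.

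**The constraints.** The remaining components of $S$ are determined by
$$\mu=\tfrac12\big(R(g)+(\operatorname{tr}k)^2-\operatorname{tr}k^2\big)-\Lambda,\qquad J=\operatorname{div}_gk-d\operatorname{tr}k .$$
By (3), $t^2\mu\in\mathcal O^{1/2}$. For $u=0$ the volume form of $g$ is $t$ times that of $h$, so that, with $\nabla$ the connection of $h$,
$$tJ=\operatorname{div}_hK-\tfrac12\operatorname{tr}\big(Kt^{-2K}\nabla t^{2K}\big)=\operatorname{div}_hK-\tfrac12\log t\;d\operatorname{tr}K^2=0 .$$
For our $u$ it follows from (14) that $t^2J(e_i)\in\mathcal X^{3/4}$. By (13), the 1-form $tJ$ is then in $\mathcal O^{1/3}$.

Let $\nu=t\sqrt{\det G}$. Up to flat terms the Bianchi identities read
$$\partial_t(\nu^2\mu)=\nu^2\operatorname{div}_gJ,\qquad \partial_t(\nu J)=\nu\,d\mu .$$
Here $\operatorname{div}_gJ=\nu^{-1}\operatorname{div}_h(\nu g^{-1}J)$ and $g^{-1}\in\mathcal O^{-3/2}$. Suppose $t^2\mu$ and $tJ$ lie in $\mathcal O^a$ with $a>0$. Integrating the first equation from $t=0$ gives $t^2\mu\in\mathcal O^{a+1/2}$, and the second then gives $tJ\in\mathcal O^{a+1/2}$. By induction, all of $S$ is flat.

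**The exact solution.** We look for $\tilde g=\hat g+w$ in wave gauge relative to $\hat g$:
$$\operatorname{Ric}(\tilde g)-\Lambda\tilde g=\tfrac12\mathcal L_Z\tilde g,\qquad Z^\gamma=\tilde g^{\alpha\beta}\big(\tilde\Gamma-\hat\Gamma\big)^\gamma_{\alpha\beta}.\tag{16}$$
Being orientable, $M$ has a global $h$-orthonormal frame $\bar f_i$. Take components in the $\hat g$-orthonormal frame $\hat e_0=\partial_t$, $\hat e_i=t^{-K}G^{-1/2}\bar f_i$, and put $D_\alpha=t\hat e_\alpha$.

This frame differs from (4) by matrices that lie in $\mathcal O^0$ together with their inverses. By (13) the $D_i$ have coefficients in $\mathcal O^{1/4}$. By (14) and $e_i'=-Ke_i$, the commutators $[D_\alpha,D_\beta]$ are combinations of the $D_\gamma$ with coefficients in $\mathcal O^0$. Hence $t$ times the connection coefficients of $\hat g$, and $t^2$ times its curvature, lie in $\mathcal O^0$. With $\tau=\log t$, Eq. (16) becomes
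$$\tilde g^{\alpha\beta}D_\alpha D_\beta w=\mathcal N(\tau,x,w,Dw)+2t^2S,\qquad \mathcal N(\tau,x,0,0)=0 .\tag{17}$$
For small $(w,Dw)$, all derivatives of $\mathcal N$ are bounded uniformly as $\tau\to-\infty$.

Since $D_0=\partial_\tau$, Eq. (17) and the commutation relations give a symmetric hyperbolic system for $U=(w,D_\alpha w)$ with uniformly bounded coefficients. The standard energies $E_j\simeq\|U\|_{H^j(M)}$, $j\ge3$, therefore obey
$$\frac{dE_j}{d\tau}\le C_j\big(E_j+\|t^2S\|_{H^j}\big)\tag{18}$$
as long as $E_3$ is small.

Solve (17) with zero Cauchy data at a sequence of times tending to $\tau=-\infty$. Because $S$ is flat, (18) gives $E_j\le C_{j,a}t^a$ for all $j$ and $a$, independently of the starting time. For small $T$ this keeps $E_3$ small, so all these solutions exist up to $t=T$. A subsequence converges to a smooth flat solution $w$.

By the Bianchi identity, $\Box_{\tilde g}Z+\operatorname{Ric}(\tilde g)Z=0$. The energy of $Z$ thus satisfies (18) without a source, so $E(\tau)\le e^{C(\tau-\tau')}E(\tau')$. Since $Z$ is flat, letting $\tau'\to-\infty$ gives $Z=0$. Hence $\tilde g$ is a vacuum metric, and it is Kasner-like with data $(h,K)$.

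We have $Q-K\in\mathcal O^{1/2}$, and the rescaled spatial connection and curvature tend to zero. The Gauss, Codazzi and Ricci equations then show that the frame components of $t^2\operatorname{Riem}(\tilde g)$ converge uniformly to their Kasner values. Therefore
$$t^4R_{abcd}R^{abcd}\longrightarrow-16\,p_1p_2p_3>0 .\tag{19}$$

**The exteriors.** Causal curves have $h$-speed $O(t^{-3/4})$, so in $(0,T)\times M$ they travel an $h$-distance $O(T^{1/4})$. The source $S$ vanishes for $\rho\ge1$. For small $T$, finite speed of propagation gives $w=0$ for $\rho\ge2$, and the metric there is exactly (2). Discard the mirror half of $M$, continue the ends by (2), and attach the regions $v>3$ of (1). This is the required MBH.

For the slice take $t=T/2$ on the core and on the ends up to $v=4$. Continue it on each end as $r=R(v)$, with $R$ nondecreasing, $dR/dv>F(R)/2$, and $dR/dv=F(R)$ once $R$ is large. The induced metric $(2\,dR/dv-F)\,dv^2+R^2\sigma$ is positive. At large $r$ it is the static metric $dr^2/F+r^2\sigma$, so the slice is complete.

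In (1), $v$ does not decrease along future causal curves. Behind the horizons $t$ strictly decreases, and a causal curve starting there covers only a finite spatial distance. Unless the curve stays in an exterior or on its horizon, it therefore reaches $t=0$. It does so in finite proper time, and (19) applies. This proves all the existence statements. The value of $\Lambda$ mattered only for the exteriors, so it is arbitrary when $n=0$.

## 4 Excluded Configurations

We first check that $\mathcal F$ is integrable for every Kasner-like vacuum metric, as predicted in [4]. Fix a point, take $f_1$ along the stretching line, and suppose that $c_0=h(f_1,[f_2,f_3])\ne0$ there. For the frame (4),
$$tC^1_{23}=c_0\,t^{1+p_1-p_2-p_3}=c_0\,t^{2p_1},$$
which is unbounded. All other independent structure functions, multiplied by $t$, are bounded at this point. For $[e_0,e_i]=-Ke_i/t$ this is immediate. If $p_2=p_3$ at the point, the estimates leading to (14) apply. Otherwise $K$ has a smooth eigenframe nearby, in which the remaining terms are $O(t^{1-p_i}|\log t|)$, $O(t^{2p_2})$ or $O(t^{2p_3})$.

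Now orthonormalize (4), by a matrix that tends to 1 with two derivatives. In an orthonormal frame $\tilde e_\alpha$, the scalar curvature is a combination of the terms $\tilde e_\alpha(\operatorname{div}\tilde e_\alpha)$ plus a quadratic form in the structure functions. In that form $(C^1_{23})^2$ has coefficient $-\frac12$. Since $\det t^K=t$ and all $p_i<1$, the divergence terms are $O(t^{-2})$. Hence
$$t^2R=-\tfrac12c_0^2\,t^{4p_1}\big(1+o(1)\big),$$
which contradicts $R=4\Lambda$.

The core of a Kasner-like MBH therefore carries a foliation, and by (2) the surfaces $\Sigma_i$ are leaves. Suppose first that the stretching line is orientable. It is then spanned by a nowhere vanishing vector field transverse to $\partial W$. By the Poincaré–Hopf theorem, the parts of the boundary where this field enters and leaves have equal Euler characteristic. This is (5).

Reeb's stability theorem [11] states that a transversely oriented foliation of a compact connected 3-manifold, tangent to a nonempty boundary and having a spherical leaf, is the product $S^2\times[0,1]$. This completes the proof of (b).

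If the stretching line is not orientable, pass to the connected double cover that orients it. The line is trivial along each $\Sigma_i$, so the cover has $2n$ boundary components. If one $\Sigma_i$ is a sphere, the cover is $S^2\times[0,1]$, and so $n=1$. Together with (b) this proves (a).

In particular, a Schwarzschild-adS black hole can share an everywhere Kasner-like singularity with at most one other black hole. That black hole must also be spherical, but its mass is arbitrary.
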